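\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\vv}{\mathbf v}
\newcommand{\CL}{\mathcal L}
\newcommand{\CB}{\mathcal B}
\newcommand{\CF}{\mathcal F}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Simplicity in critical regularity]{Simplicity of the contactomorphism and diffeomorphism groups of critical regularity}
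\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a connected contact manifold $(M^{2n+1},\alpha)$, consider the compactly supported contactomorphisms which, together with their conformal exponents, are of class $C^{r,\delta}$. We prove that the identity component of this group is simple whenever $r+\delta>1$. This includes the exponent $(n+1,\frac12)$ left open by Oh. The same proof shows that $\Diff_c^{d+1}(M)_0$ is simple for every connected manifold of dimension $d\geq1$, which is the case left open by Mather. The main new step replaces Mather's homothety by a random expanding family of maps close to the identity.
\end{abstract}

\keywords{Contactomorphism group, diffeomorphism group, simplicity, critical regularity, expander, paraproduct}
\maketitle
\tableofcontents

\section{Introduction}

Let $(M,\xi)$ be a connected smooth contact manifold of dimension $2n+1\geq3$ with a contact form $\alpha$. All manifolds are without boundary. A coorientation preserving contactomorphism $f$ satisfies $f^*\alpha=e^{\ell_f}\alpha$, and $\ell_f$ is called its \emph{conformal exponent}. In finite regularity one has to prescribe the regularity of $\ell_f$ as well as that of $f$.

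\begin{defn}\label{defn:group}
Let $r\geq1$ be an integer, $0\leq\delta\leq1$, and $C^{r,0}=C^r$. We write $\Cont_c^{(r,\delta)}(M,\alpha)$ for the group of compactly supported contactomorphisms $f$ such that both $f$ and $\ell_f$ are of class $C^{r,\delta}$. The elements supported in a given compact set carry the $C^{r,\delta}$ topology of the pair $(f,\ell_f)$, and the whole group carries the inductive limit topology. The subscript $0$ denotes the identity component.
\end{defn}

\subsection{Statement of main results}

The following is the state of the simplicity problem.
\begin{itemize}
\item (Mather \cite{Ma1,Ma2}, Thurston \cite{Th}) For a connected $d$-manifold, $\Diff^r_c(M)_0$ is simple if $1\leq r\leq\infty$ and $r\neq d+1$. See \cite{CKK} for refinements involving moduli of continuity.
\item (Tsuboi \cite{T2}, Rybicki \cite{Ry}) The identity component of the $C^r$ contactomorphism group is simple for $1\leq r<n+\frac32$ and for $r=\infty$, respectively.
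\item (Oh \cite{Oh}) The same conclusion is obtained for the exponents $(r,\delta)\neq(n+1,\frac12)$. The remaining exponent is posed there as the contact counterpart of Mather's case $r=d+1$.
\end{itemize}
We remove both exceptions.

\begin{thm}\label{thm:contact}
The group $\Cont_c^{(r,\delta)}(M,\alpha)_0$ is perfect and simple for all $r\geq1$ and $0\leq\delta\leq1$ with $r+\delta>1$. In particular this holds for $(r,\delta)=(n+1,\frac12)$.
\end{thm}

The one pair not covered, $(1,0)$, lies in Tsuboi's range.

\begin{thm}\label{thm:diff}
Let $M$ be a connected manifold of dimension $d\geq1$. For every integer $r\geq2$, including $r=d+1$, the groups $\Diff_c^r(M)_0$ and $\Diff_c^{(r-1,1)}(M)_0$ are perfect and simple.
\end{thm}

Together with the theorems of Mather and Thurston this gives the following.

\begin{cor}
For every connected manifold $M$ of positive dimension and every $1\leq r\leq\infty$, the group $\Diff^r_c(M)_0$ is simple. In particular $\Diff^2_+(S^1)$ is simple.
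\end{cor}

The proofs of Theorems \ref{thm:contact} and \ref{thm:diff} use none of the perfectness results listed above.

\begin{rem}\label{rem:convention}
In \cite{Oh} the H\"older group is displayed as $\Cont^r(M,\alpha)\cap\Diff^{(r,\delta)}(M)$. Read literally, this asks only for $\ell_f\in C^r$. The fixed point argument there is run on potentials of class $C^{r+1,\delta}$, and these parametrize exactly the maps of Definition \ref{defn:group} near the identity. It is for this group that we answer Oh's question. The two readings agree for $\delta=0$. For $\delta>0$ we prove nothing about the larger group.
\end{rem}

\subsection{Replacing the homothety by an expander}

In Mather's scheme a homothety of ratio $A$ multiplies the $C^r$ norm by $A^{1-r}$, and folding the support back costs $A^d$. Nothing is gained when $r=d+1$; see \cite{Ma3}. For integer $r+\delta$ we reduce the norm without rescaling.
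\begin{enumerate}
\item We split $f$ into many nearly equal factors and translate them at random. Afterwards the top derivative is small outside a set of tiny measure.
\item We split the result into $K$ factors. Up to small errors, each is a product of boundedly many maps supported in disjoint tiny sets.
\item An expanding family of maps moves all these sets almost apart from one another. The sup norm thereby drops by a factor comparable to $K$.
\end{enumerate}
The conjugating maps have size $\eps$, and their number is only a power of $\log(1/\eps)$. This allows us to collect infinitely many such reductions into two commutators by an infinite repetition, a device we take from Tsuboi's work \cite{T1,T2}.

Expanding families close to the identity were first constructed by Bourgain and Yehudayoff \cite{BY}; see also \cite{BIS}, and \cite{DW} for an earlier multiscale construction. We need different quantitative information, and we give a probabilistic construction modelled on random lifts of graphs \cite{BL,ACKM}.

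Two further ingredients are specific to the contact case. The splittings in (1) and (2) require a chart other than the usual generating function, and we build one from Bony's paraproduct \cite{Bo}. For $0<\delta<1$ we keep Mather's fixed point argument, but we apply different contact scalings to different cones of frequencies.

\subsection{Discussion and open problems}

Step (3) lowers the $L^\infty$ norm of the top derivative but not its $L^1$ norm. This is consistent with Mather's theorem \cite{Ma4} that the $C^{1+\mathrm{bv}}$ group of the line is not perfect. We leave the following open.

\begin{ques}
Is the identity component of the larger group of Remark \ref{rem:convention} simple for $(r,\delta)=(n+1,\frac12)$? Do our theorems hold for every concave modulus of continuity?
\end{ques}

The paper is organized as follows. Section \ref{sec:notation} fixes the notation and states a local theorem. Part 1 constructs the two charts. Part 2 constructs the expanding family and uses it to separate supports. Part 3 proves the local theorem and deduces the main theorems. For the standard tools of harmonic analysis we refer to \cite{St1,St2}.

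\section{Notations and conventions}\label{sec:notation}

We treat two cases together. Case (D) concerns diffeomorphisms of $\R^d$. Case (C) concerns contactomorphisms of $\R^d$, $d=2n+1$, with coordinates $(q,p,z)$ and $\alpha=dz-p\cdot dq$.

Put $\sigma=r+\delta>1$, assumed to be an integer in case (D). We write $C^{\sigma+i}$ for $C^{r+i,\delta}$ and $\|\cdot\|_{\sigma+i}$ for its norm. For integer $\sigma$ there are thus two possible spaces, $\delta=0$ and $\delta=1$, both normed by $\max_{i\leq\sigma}\|D^i\cdot\|_{L^\infty}$. Let $I_\rho=[-\rho,\rho]^d$, let $C^\sigma_\rho$ be the space of $C^\sigma$ functions supported in $I_\rho$, and let $G_\rho$ be the group of maps of our class supported in $I_\rho$. Constants $C,c>0$ depend only on $d$, $\sigma$ and a bound for $\rho$. Lebesgue measure is written $|\cdot|$, and $[a,b]=aba^{-1}b^{-1}$.

Put $\vv_f=f-\id$ in case (D), $\vv_f=(f-\id,\ell_f)$ in case (C), and $\|f\|=\|\vv_f\|_\sigma$. Then
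\begin{equation}\label{eq:cocycle}
\vv_{fg}=\vv_f\circ g+\vv_g,\quad
\vv_{fg^{-1}}=(\vv_f-\vv_g)\circ g^{-1},\quad
\vv_{gfg^{-1}}=(\vv_f+\vv_g\circ f-\vv_g)\circ g^{-1}.
\end{equation}
For any diffeomorphism $g$ with $\gamma=\|g-\id\|_\sigma$ small, the chain rule gives
\begin{equation}\label{eq:chain}
\begin{gathered}
\|F\circ g\|_\sigma\leq(1+C\gamma)\|F\|_\sigma,\qquad
\|F\circ g-F\|_\sigma\leq C\gamma\|F\|_{\sigma+1},\\
\|D^\sigma(F\circ g)-(D^\sigma F)\circ g\|_{L^\infty}\leq C\gamma\|F\|_\sigma\quad\text{if }\sigma\in\Z.
\end{gathered}
\end{equation}
Also $\|f^{-1}\|\leq2\|f\|$ and $\|f_1\cdots f_N\|\leq2\sum\|f_i\|$ whenever the right sides are small.

A \emph{potential} is a vector field $u=X_u$ in case (D), where we put $s=\sigma$ and $\CL u=u$. In case (C) it is a function $u$, and we put $s=\sigma+1$ and
\[
X_u=-u_p\cdot\partial_q+(u_q+pu_z)\cdot\partial_p+(u-p\cdot u_p)\partial_z,\qquad \CL u=(X_u,u_z).
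\]
Thus $\alpha(X_u)=u$. Vector fields are always cut off by cutting off their potentials. We define $g_*u$ by $X_{g_*u}=g_*X_u$.

Let $Y_1,\dots,Y_d$ be the coordinate fields in case (D), and the fields $\partial_{q_i}$, $\partial_{p_i}+q_i\partial_z$, $\partial_z$ in case (C). We call the maps $\tau^t=\exp\sum t_aY_a$, $t\in\R^d$, \emph{translations}. They are affine, and $(t,x)\mapsto(\tau^tx,x)$ is a diffeomorphism.

Let $g$ be a smooth element of the group. Suppose that $\|u\|_s$ and $\|\phi\|$ are $O(\eta)$. Then, with errors measured in $C^\sigma$ and constants depending on finitely many derivatives of $g^{\pm1}$,
\begin{equation}\label{eq:linear-conj}
\vv_f=(\CL u)\circ\phi+O(\eta^2)\quad\Longrightarrow\quad
\vv_{gfg^{-1}}=(\CL g_*u)\circ(g\phi g^{-1})+O(\eta^2).
\end{equation}
Indeed Taylor's formula gives $\vv_f+\vv_g\circ f-\vv_g=M_g\vv_f+O(\eta^2)$ for a smooth matrix function $M_g$, and $M_g\CL u=(\CL g_*u)\circ g$.

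\begin{rem}[Infinite products]\label{rem:glue}
Let $m\geq2$ be an integer. Let $F_\nu$ be compactly supported in disjoint open sets $O_\nu\subset I_5$ with $\sum(\diam O_\nu)^d<\infty$, and let $\|D^mF_\nu\|_{L^\infty}\leq\eta$. Then $F=\sum F_\nu$ converges in $W^{m,1}$, and uniformly with its derivatives of order less than $m$. Hence $\|F\|_m\leq C\eta$. If all $D^mF_\nu$ are continuous, then $D^mF$ is continuous exactly when $\|D^mF_\nu\|_{L^\infty}\to0$. We use this to add potentials, and to multiply small group elements with disjoint supports.
\end{rem}

The main theorems will be deduced from the following local statement.

\begin{thm}\label{thm:local}
There are $\eta_0,\rho_*>0$ such that every $f\in G_1$ with $\|f\|\leq\eta_0$ is a product of commutators of elements of the identity component of $G_{\rho_*}$.
\end{thm}

\part{Two parametrizations by potentials}

\section{Generating functions}

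In case (D) put $A_u=\id$ and $A'_u=\id+u$. In case (C) put
\[
A_u(q,p,z)=\Big(q,\frac{p-u_q}{1+u_z},z\Big),\qquad
A'_u(q,p,z)=(q-u_p,\ p,\ z+u-p\cdot u_p).
\]
In both cases let $\Phi(u)=A'_u\circ A_u^{-1}$. This is the classical generating function chart.

\begin{lem}\label{lem:Phi}
The map $\Phi$ is a bijection between neighborhoods of $0\in C^s_\rho$ and of $\id\in G_\rho$, with $C^{-1}\|u\|_s\leq\|\Phi(u)\|\leq C\|u\|_s$. Moreover:
\begin{enumerate}
\item If the $1$-jets of $u$ and $u'$ agree off a set $Z$, then $\Phi(u')^{-1}\Phi(u)$ is the identity off $A_u(Z)$.
\item $\|\vv_{\Phi(u)}-\vv_{\Phi(u')}\|_0\leq C\|u-u'\|_1$ and $\|\vv_{\Phi(u)}-\CL u\|_\sigma\leq C\|u\|_{s+1}^2$.
\item If $\sigma\in\Z$, then $\|D^su\|_{L^K}\leq C\|D^\sigma\vv_{\Phi(u)}\|_{L^K}$ for all $K\geq1$.
\end{enumerate}
\end{lem}

\begin{proof}
Only case (C) needs a proof. One computes $A_u'^*\alpha=(1+u_z)A_u^*\alpha$. So $\Phi(u)$ is contact, and
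\[
\vv_{\Phi(u)}=\big(A'_u-A_u,\ \log(1+u_z)\big)\circ A_u^{-1}.
\]
With \eqref{eq:chain} this gives (1), (2) and the upper bound. Conversely let $f=(Q,P,Z)$ be small and $\lambda=e^{\ell_f}$. Regard $u=Z-z-P\cdot(Q-q)$ as a function of the coordinates $(q,P,z)$. The contact condition reads
\[
du=(P-\lambda p)\cdot dq+(q-Q)\cdot dP+(\lambda-1)\,dz.
\]
Hence $u\in C^s_\rho$, $\|u\|_s\leq C\|f\|$ and $f=\Phi(u)$. For integer $\sigma$ we also get $|D^su|\leq C\sum_{i\leq\sigma}|D^i\vv_f|\circ A_u$. Now (3) follows from the Poincar\'e inequality for functions supported in $I_\rho$, whose constant does not depend on $K$.
\end{proof}

\section{A chart with quadratic error}

Because of the composition with $A_u^{-1}$, the second estimate in Lemma \ref{lem:Phi} (2) loses a derivative. We now remove this loss. For a parametrization without loss in Folland--Stein spaces, obtained by a different method, see \cite{BD}.

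\begin{lem}\label{lem:para}
There is a bounded bilinear map $\Pi:C^\sigma_\rho\times C^\sigma_\rho\to C^\sigma_\rho$ such that the one-form $\CB(b,a)=b\,da-d\,\Pi(b,a)$ is of class $C^\sigma$ and $\|\CB(b,a)\|_\sigma\leq C\|a\|_\sigma\|b\|_\sigma$. The same $\Pi$ works for all smaller exponents greater than $1$.
\end{lem}

\begin{proof}
By scaling let $\rho=1$. By a fixed partition of unity we may assume that $a$ is supported in $I_1\cap\{\omega_ix_i\leq\frac12\text{ for all }i\}$, for some $\omega\in\{\pm1\}^d$. Choose a smooth $\varphi$ supported in $\{0\leq\omega_ix_i\leq\frac12\text{ for all }i\}$, with integral $1$ and with vanishing moments of orders $1,\dots,r+2$. For $j\geq0$ let $S_j$ be convolution with $2^{jd}\varphi(2^j\cdot)$, and let $S_{-1}=0$, $\Delta_j=S_j-S_{j-1}$. Put
\[
\Pi(b,a)=\sum_{j\geq0}S_{j-1}b\,\Delta_ja.
\]
It is supported in $I_1$, since each $\Delta_ja$ is. Telescoping $S_jb\,S_jda$ gives
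\[
\CB(b,a)=\sum_j\Delta_jb\,S_jda-\sum_j\Delta_ja\,S_{j-1}db.
\]
So it suffices to bound $\sum_j\Delta_jb\,S_{j'}e$ in $C^\sigma$ when $\|b\|_\sigma,\|e\|_{\sigma-1}\leq1$ and $j'$ is $j$ or $j-1$.

If $\sigma\notin\Z$, the $i$-th derivative of the $j$-th term is $O(2^{j(i-\sigma)})$ for $0\leq i\leq r+1$, and this implies the bound. If $\sigma\in\Z$, then $e$ is Lipschitz. Apply $D^\sigma$. The terms in which a derivative falls on $S_{j'}e$ are $O(2^{-j})$. The remaining terms add up to
\[
e\,D^\sigma b+\sum_j\Delta_jD^\sigma b\,(S_{j'}e-e),
\]
and the terms of this series are also $O(2^{-j})$. The result is bounded, and it is continuous if $D^\sigma b$ is. Finally $d\,\Pi=b\,da-\CB$ bounds $\Pi$ in $C^\sigma$.
\end{proof}

\begin{prop}\label{prop:Psi}
For $\rho\geq1$ there is a homeomorphism $\Psi_\rho$ between neighborhoods of $0\in C^s_\rho$ and of $\id\in G_\rho$ such that
\[
\|\vv_{\Psi_\rho(w)}-\CL w\|_\sigma\leq C\|w\|_s^2,\qquad \|w\|_s\leq C\|\Psi_\rho(w)\|.
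\]
The sizes of the neighborhoods are locally uniform in $\rho$. In particular small elements of $G_\rho$ lie in its identity component.
\end{prop}

\begin{proof}
In case (D) take $\Psi_\rho=\Phi$. In case (C) write one-forms as $\beta=\mu\alpha+b\cdot dq-a\cdot dp$, and extend $\Pi$ and $\CB$ to vectors by summing over the components. By the inverse function theorem in $C^\sigma_\rho$, the equation
\[
\beta+\CB(b,a)=dw
\]
has a unique small solution $\beta=dw+O(\|w\|_s^2)$. Put $u=w+\Pi(b,a)$, so that $du=\beta+b\cdot da$, and let
\[
f=\Psi_\rho(w)=(q+a,\ p+b,\ z+u+p\cdot a).
\]
Then $f^*\alpha=\alpha+du+a\cdot dp-b\cdot dq-b\cdot da=(1+\mu)\alpha$. Hence $f\in G_\rho$, and the linear part of $\vv_f$ is $\CL w$.

Conversely a small $f\in G_\rho$ determines $a,b,u,\mu\in C^\sigma_\rho$ by the same formulae, and $du=\beta+b\cdot da$. Then $w=u-\Pi(b,a)$ satisfies $dw=\beta+\CB(b,a)$. So $w\in C^s_\rho$, and $w$ depends continuously on $f$.
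\end{proof}

\begin{cor}[Splitting]\label{cor:split}
Every small $f\in G_\rho$ can be written, for any $N\geq1$, as $f=f_N\cdots f_1$ with $f_i\in G_\rho$ and
\[
\Big\|\vv_{f_i}-\frac1N\vv_f\circ\phi_i\Big\|_\sigma\leq C\|f\|^2,\qquad \phi_i\in G_\rho,\quad\|\phi_i\|\leq C\|f\|.
\]
\end{cor}

\begin{proof}
Write $f=\Psi_\rho(w)$ and $F_i=\Psi_\rho(iw/N)$. Take $f_i=F_iF_{i-1}^{-1}$ and $\phi_i=F_{i-1}^{-1}$, and use \eqref{eq:cocycle}.
\end{proof}

\part{Expansion and separation of supports}

From here through Section \ref{sec:repetition}, $\sigma\geq2$ is an integer. For small $\eps>0$ we put
\[
K=\lceil\log(1/\eps)\rceil,\qquad k=K^{16}.
\]

\section{An expanding family close to the identity}

\begin{thm}\label{thm:expander}
There is $\kappa\geq d$ such that for every sufficiently small $\eps$ there are $g_1,\dots,g_k\in G_5$ with $\|\vv_{g_i}\|_{\sigma+1}\leq\eps$ and
\begin{equation}\label{eq:expansion}
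\frac1k\sum_{i=1}^k|g_i(S)\cap S'|\leq\frac CK\sqrt{|S|\,|S'|}
\end{equation}
for all measurable $S,S'\subset I_2$ of measure at most $\eps^\kappa$.
\end{thm}

\subsection{The random maps}

Let $R=4(d+\sigma+3)$ and $a_j=\eps^{R^j}$ for $j\geq0$. A \emph{$j$-cell} is a half-open cube of the grid $a_j\Z^d$. We call $i\in\{1,\dots,k\}$ a \emph{label}.

For each label $i$, each \emph{level} $j\geq1$ and each $c\in a_{j-1}\Z^d\cap I_4$, choose independently a vector $t=t_{i,j,c}$ such that $t/a_j$ has a fixed smooth density supported in the unit ball. Cut off $\sum t_aY_a$ by a rescaled fixed bump function which equals $1$ on $c+I_{2a_{j-1}}$ and is supported in $c+I_{3a_{j-1}}$, and take the time-one map. Let $\theta_{i,j}$ be the product of these maps over $c$, in a fixed order.

The supports of the factors have bounded overlap. So for $\theta_{i,j}$, and for any partial product of its factors, the $C^{\sigma+1}$ norm of $\vv$ is at most $Ca_ja_{j-1}^{-\sigma-2}\leq a_j^{3/4}$. Put $g_i^{(j)}=\theta_{i,j}\cdots\theta_{i,1}$ and $g_i=\lim_jg_i^{(j)}$. Then $\|\vv_{g_i}\|_{\sigma+1}\leq\eps$ and
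\begin{equation}\label{eq:tail}
\|g_i-g_i^{(j-1)}\|_1\leq Ca_j^{3/4}.
\end{equation}
Let $\CF_j$ be the sigma-field generated by the levels $\leq j$. Conditionally on $\CF_{j-1}$, the following hold.
\begin{itemize}
\item[(P1)] The point $g_i^{(j)}(x)$ depends only on those $t_{i,j,c}$ with $|c-g_i^{(j-1)}(x)|\leq Ca_{j-1}$.
\item[(P2)] For $x\in I_{7/2}$, each of $g_i^{(j)}(x)$ and $g_i(x)$ has a density $p(x,y)\leq Ca_j^{-d}$, with Lipschitz constant at most $Ca_j^{-d-1}$ in $(x,y)$.
\end{itemize}
To see (P2), let $c$ be a grid point nearest to $g_i^{(j-1)}(x)$, and fix all variables except $t=t_{i,j,c}$. Near $x$ either map has the form $\psi\circ\tau^t\circ\psi'$, where $\psi,\psi'$ are $C^2$-close to the identity and do not depend on $t$. Change variables from $t$ to $y$, and then average over the other variables.

\subsection{Absence of small clusters}

A nonempty finite set $X\subset I_3$ is a \emph{$j$-cluster} if every $x\in X$ has at least $K^2$ labels $i$ such that
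\[
|g_i(x)-y|\leq a_j^{3/4}\quad\text{or}\quad|g_i(y)-x|\leq a_j^{3/4}\qquad\text{for some }y\in X.
\]
A $j$-cluster is a $j'$-cluster for all $j'\leq j$.

\begin{lem}\label{lem:cluster}
With probability tending to $1$ as $\eps\to0$, for all $j\geq2$ every $j$-cluster has more than $R^{j+1}K+1$ points.
\end{lem}

\begin{proof}
Let $N_j(X)$ be the number of $j$-cells meeting $X$. Fix $j\geq1$ and put $a=a_{j+1}$. Suppose that a $(j+1)$-cluster $X$ satisfies
\begin{equation}\label{eq:bad-cluster}
N:=N_{j+1}(X)\leq\min\big(c_0K^2N_{j-1}(X),\ a^{-1/10}\big),
\end{equation}
where $c_0$ is a small constant. Let $Z$ be the set of centers of these $N$ cells. Pick a point of $X$ in each $(j-1)$-cell meeting $X$. By \eqref{eq:tail}, each picked point $x$ gives $K^2$ pairs $(z,i)$ with distinct labels, $z\in Z$, and
\begin{equation}\label{eq:hit}
\dist\big(g_i^{(j)}(z),Z\big)\leq Ca^{3/4}.
\end{equation}
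Here $z$ is within $Ca^{3/4}$ of $x$ or of $g_i^{-1}(x)$. So, for a fixed label and a fixed $C_1$, a ball of radius $C_1a_{j-1}$ contains boundedly many of these $z$, counted with multiplicity. If $c_0$ is small, we can therefore keep $8N$ pairs such that those with equal labels are $C_1a_{j-1}$-separated.

Now fix $Z$ and a separated list of $8N$ pairs. For $C_1$ large, (P1) shows that the events \eqref{eq:hit} are independent given $\CF_{j-1}$. By (P2) each has probability at most $CNa^{3d/4}a_j^{-d}\leq Na^{d/2}$. Since $kN^2\leq a^{-1/4}$, the probability that some $X$ satisfies \eqref{eq:bad-cluster} is at most
\[
\sum_{1\leq N\leq a^{-1/10}}(Ca^{-d})^N(kN)^{8N}(Na^{d/2})^{8N}\leq\sum_{N\geq1}(Ca)^N.
\]
The sum of these bounds over $j$ tends to $0$ with $\eps$. If \eqref{eq:bad-cluster} never occurs, induction gives $N_j(X)\geq(c_0K^2)^{\lfloor j/2\rfloor}$ for every $j$-cluster, because this number is below $a_j^{-1/10}$. For large $K$ it exceeds $R^{j+1}K+1$ for all $j\geq2$.
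\end{proof}

\subsection{Counting closed walks}

The second count in the next proof follows F\"uredi and Koml\'os \cite{FK}.

\begin{lem}\label{lem:walks}
Consider a bipartite multigraph with degrees at most $k$, and let $1\leq k_0\leq k$. Suppose that either $m\leq k_0$, or every nonempty induced subgraph on at most $m+1$ vertices has a vertex of degree less than $k_0$. Then at most $(Ck_0k^{7/4})^m$ closed walks of length $2m$ from a given vertex use each of their edges at least twice.
\end{lem}

\begin{proof}
Such a walk has at most $m$ distinct edges. Suppose $m\leq k_0$, and mark the steps which use an edge for the first time. There are at most $m$ of them, with at most $k$ choices each. The other steps have at most $m$ choices each. This gives at most $(4km)^m$ walks.

In the other case, consider walks with $v+1$ vertices, $v\leq m$. The edges by which new vertices are reached form a rooted tree. We order the children of each vertex by their times of discovery. There are at most $(4k)^v$ such ordered trees in the graph. Fix one. We count the corresponding walks in two ways.

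First, delete vertices of small degree one at a time from the subgraph induced on the $v+1$ vertices. This writes its adjacency matrix as $P+P^T$, where $P$ has row sums at most $k_0$ and column sums at most $k$. So its norm is at most $2\sqrt{k_0k}$, and there are at most $(4k_0k)^m$ walks.

Second, give each step one of four types: (a) a first use of a tree edge; (b) a second use, toward the root; (c) a second use, away from the root; (d) any other step. There are $2(m-v)$ steps of type (d). Record all the types, and mark the tree edges whose second use has type (c). This costs a factor $4^{2m}2^v$. Given the past, steps of types (a) and (b) are then determined. So is a step of type (c) from a vertex with just one marked child edge.

At a vertex with $l\geq2$ marked child edges, the exits of types (a), (b), (c) outnumber the entries of these types by at least $2l-2\geq l$. Since the walk is closed, this vertex has at least $l$ entries of type (d). Hence at most $4(m-v)$ steps are undetermined, and there are at most $C^mk^{4(m-v)}$ walks.

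Use the first count for $v\leq3m/4$ and the second for $v>3m/4$, multiply by $(4k)^v$, and sum over $v$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:expander}}

Fix a smooth $0\leq\chi\leq1$, equal to $1$ on $I_2$ and supported in $I_{5/2}$. On $L^2(\R^d)$ define
\[
U_iF=\chi\cdot(F\circ g_i),\qquad T=\frac1k\sum_iU_i,\qquad T_j=\E[T\mid\CF_j],\qquad D_j=T_j-T_{j-1}.
\]
Then $\|U_i\|\leq2$, and $T_j\to T$ strongly by \eqref{eq:tail}. By (P2), the operator $\E[U_i\mid\CF_j]$ has a kernel supported in $I_3\times I_3$, bounded by $Ca_{j+1}^{-d}$, with Lipschitz constant at most $Ca_{j+1}^{-d-1}$.

\smallskip\noindent\emph{Step 1: with probability tending to $1$, $\|D_j\|\leq C/K$ for all $j\geq1$.}
Condition on $\CF_{j-1}$. Form a bipartite multigraph on two copies of the set of $(j-1)$-cells. It has an edge $e=(Q,i,Q')$ whenever $Q$ meets $\supp\chi$ and $\dist(g_i^{(j-1)}(Q),Q')\leq a_{j-1}$. Then
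\[
kD_j=\sum_eB_e,\qquad B_e=1_Q\big(\E[U_i\mid\CF_j]-\E[U_i\mid\CF_{j-1}]\big)1_{Q'}.
\]
Each $B_e$ has mean zero, norm at most $4$, and Hilbert--Schmidt norm at most $Ca_{j+1}^{-d}$.

Sort the edges into boundedly many classes according to the grid coordinates of $Q$ and $Q'$ modulo a large fixed integer. Within a class, distinct edges with the same label are far apart at both ends. So each vertex has at most one edge of each label, and the $B_e$ are independent by (P1).

Put $m=R^jK$ and $k_0=K^2$. On the event of Lemma \ref{lem:cluster}, each class satisfies the hypothesis of Lemma \ref{lem:walks}. Indeed $m\leq k_0$ for $j\leq2$. For $j\geq3$, the centers of the vertices of a subgraph of minimal degree at least $k_0$ form a $(j-1)$-cluster, so there are more than $m+1$ of them.

That hypothesis depends only on $\CF_{j-1}$. Assume it for one class, and let $B$ be the sum of the $B_e$ in this class. Expand $\tr(BB^*)^m$ as a sum over closed walks. A walk which uses some edge exactly once has expectation zero. Any other walk contributes at most $C4^{2m}a_{j+1}^{-2d}$, and there are at most $Ca_{j-1}^{-d}$ starting vertices. Since $a_{j+1}^{-1}\leq e^{Rm}$, we obtain
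\[
\E\big[\|B\|^{2m}\mid\CF_{j-1}\big]\leq(CK^2k^{7/4})^m=(Ck^2/K^2)^m.
\]
By Markov's inequality, $\|B\|\leq Ck/K$ outside an event of probability $e^{-m}$. Summing over the classes and over $j$ proves Step 1.

\smallskip\noindent\emph{Step 2: summation over the levels.}
By the Lipschitz bound on the kernels, $D_j$ and $D_j^*$ map $L^2$ to the Sobolev space $H^1$ with norm at most $Ca_{j+1}^{-d-1}$.

Let $T'$ be formed like $T$ from the maps $g_i^{(j-1)}$. By \eqref{eq:tail}, $T-T'$ and its adjoint map $H^1$ to $L^2$ with norm at most $Ca_j^{3/4}$. Since $T'$ is $\CF_{j-1}$-measurable, the same holds for $D_j$ and $D_j^*$. Thus
\[
\|D_lD_j^*\|+\|D_l^*D_j\|\leq Ca_l^{3/4}a_{j+1}^{-d-1}\leq Ca_l^{1/2}\qquad(l\geq j+2).
\]
On the event of Step 1, the Cotlar--Stein lemma now gives
\[
\|T-T_0\|\leq\sup_j\sum_l\max\big(\|D_lD_j^*\|,\|D_l^*D_j\|\big)^{1/2}\leq C/K.
\]
The kernel of $T_0$ is at most $C\eps^{-Rd}$. Therefore
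\[
\frac1k\sum_i|g_i(S)\cap S'|\leq2\langle1_S,T1_{S'}\rangle\leq\frac CK\sqrt{|S||S'|}+C\eps^{-Rd}|S||S'|.
\]
This proves the theorem with $\kappa=Rd+1$.\qed

\section{Thin elements and separation of their supports}

Fix $g_1,\dots,g_k$ as in Theorem \ref{thm:expander}.

\begin{defn}
A small $h\in G_{3/2}$ is \emph{thin} if it is a product, as in Remark \ref{rem:glue}, of \emph{pieces} compactly supported in disjoint open sets $O\subset I_{3/2}$ with $\sum(\diam O)^d\leq\eps^{\kappa+2}$.
\end{defn}

The next lemma is a Calder\'on--Zygmund truncation \cite{CZ} of the generating function.

\begin{lem}\label{lem:truncation}
Let $1\leq\rho\leq\frac43$ and let $\eta$ be small. Suppose $y\in G_\rho$ satisfies $\|y\|\leq\eta$ and $\|D^\sigma\vv_y\|_{L^K}\leq\eta/K$. Then $y=e\,h_1\cdots h_{N_0}$ in $G_{\rho+\eps}$, where $N_0$ depends only on $d$, $\|e\|\leq C\eta/K$, and the $h_l$ are thin with $\|h_l\|\leq C\eta$.
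\end{lem}

\begin{proof}
Write $y=\Phi(u)$. By Lemma \ref{lem:Phi} (3), for a large constant $C_1$ the set $E=\{|D^su|>C_1\eta/K\}$ has measure at most $(C/C_1)^K\leq\eps^{\kappa+3}$. Let $\Omega$ be the open set where the uncentered maximal function of $1_E$ exceeds $1/K$. Then $|\Omega|\leq CK\eps^{\kappa+3}$ and $\Omega\subset I_{\rho+\eps}$, and $E\setminus\Omega$ is a null set.

Take a Whitney decomposition of $\Omega$ into cubes $Q$ with $10\diam Q\leq\dist(Q,\Omega^c)\leq C\diam Q$. Take the usual partition of unity $\chi_Q$, with $\supp\chi_Q\subset\frac32Q$. Split the cubes into $N_0$ classes, in each of which the cubes $2Q$ are disjoint. Let $P_Q$ be the polynomial of degree at most $s$ such that all derivatives of $u-P_Q$ of order at most $s$ have mean zero on $Q$. Put $u_Q=\chi_Q(u-P_Q)$.

The norm $\|D^su_Q\|_{L^\infty}$ is at most $C$ times the oscillation of $D^su$ on $2Q$. So Remark \ref{rem:glue} applies to each class, for either value of $\delta$. Let $u^0=u-\sum_Qu_Q$, and let $u^l$ be $u^0$ plus the $u_Q$ of the first $l$ classes. Then $u^l\in C^s_{\rho+\eps}$ and $\|u^l\|_s\leq C\eta$.

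Almost everywhere off $\Omega$ we have $|D^su^0|=|D^su|\leq C\eta/K$. On $\Omega$ we have $u^0=\sum\chi_QP_Q$. A bounded dilate of $Q$ meets $\Omega^c$, so the mean of $|D^su|$ over any fixed dilate of $Q$ is at most $C\eta/K$. Hence $|D^sP_Q|\leq C\eta/K$. If $2Q$ meets $2Q'$, the Poincar\'e inequality also gives
\[
|D^i(P_Q-P_{Q'})|\leq C(\diam Q)^{s-i}\eta/K\quad\text{on }2Q,\qquad 0\leq i\leq s.
\]
It follows that $\|u^0\|_s\leq C\eta/K$.

Put $e=\Phi(u^0)$ and $h_l=\Phi(u^{l-1})^{-1}\Phi(u^l)$. By Lemma \ref{lem:Phi} (1), $h_l$ is a product of pieces compactly supported in the disjoint sets $A_{u^l}(\operatorname{int}2Q)$, with $Q$ in the $l$-th class. The sum of the $d$-th powers of their diameters is at most $C|\Omega|\leq\eps^{\kappa+2}$.
\end{proof}

The pieces of a thin element may have very different sizes. We place them from large to small, and we place a cube early as soon as it is in danger of being blocked. A similar precaution is used for routing in networks \cite{FFP}.

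\begin{lem}\label{lem:packing}
Let $N\leq N_0K$. Let $\mathcal E$ be a family of half-open dyadic cubes meeting $I_{3/2}$, whose union $E$ has measure at most $\eps^{\kappa+1}$. Then there are a disjoint family $\mathcal Q$ of dyadic cubes and labels $i(Q,l)$, for $Q\in\mathcal Q$ and $1\leq l\leq N$, with the following properties.
\begin{enumerate}
\item Each member of $\mathcal E$ lies in a member of $\mathcal Q$.
\item The pairs $(Q,l)$ can be colored with $C$ colors so that the sets $g_{i(Q,l)}(3Q)$ of each color are disjoint.
\end{enumerate}
\end{lem}

\begin{proof}
Each pair $(Q,l)$ will receive its own \emph{target}. This is a dyadic cube $W$ of the same size as $Q$ which meets some $g_i(Q)$, and that $i$ will be $i(Q,l)$. Fix a large odd integer $\Lambda$ depending only on $d$.

We go through the dyadic generations, starting with the largest size in $\mathcal E$, and select cubes among those meeting $I_{3/2}$. At any moment let $\Omega$ be the union of the selected cubes. Let $Y$ and $Y^+$ be the unions of the cubes $\Lambda W$ and $3\Lambda W$ over all current targets. Let $Y^-$ be the value of $Y$ at the start of the current generation. Call a cube $Q$ of the current generation \emph{blocked} if $g_i(Q)$ meets $Y$ for more than $k/2$ labels.

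As long as some cube of the current generation outside $\Omega$ belongs to $\mathcal E$ or is blocked, select one such cube. Then reassign targets to all selected cubes of this generation, so that the targets are disjoint from $Y^-$ and every earlier target remains a target. Each generation ends after finitely many selections. We show by induction that the reassignment is always possible and that $|\Omega|\leq2|E|$.

Just after a selection, $|\Omega|\leq3|E|$ and $|Y^+|\leq CN|E|\leq\eps^\kappa$. Let $S$ be the union of all cubes which were blocked when selected. For each of them, $g_i(Q)\subset Y^+$ for more than $k/2$ labels. So \eqref{eq:expansion} gives
\[
|S|\leq CK^{-2}|Y^+|\leq CK^{-1}|E|\leq|E|.
\]
Since $\Omega\subset E\cup S$, we get $|\Omega|\leq2|E|$.

Every selected cube $Q$ of the current generation has at least $k/2$ labels with $g_i(Q)\cap Y^-=\emptyset$. Indeed its parent was not blocked at the end of the previous generation, and in the first generation $Y^-$ is empty. As $Y^-$ is a union of larger dyadic cubes, these sets $g_i(Q)$ are covered by admissible targets for $Q$.

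Let $S$ now be the union of any subfamily of the selected cubes of this generation, and let $S'$ be the union of their admissible targets. If $|S'|<N|S|$, then \eqref{eq:expansion} gives $|S|\leq CK^{-2}|S'|<|S|$, which is absurd. So Hall's condition holds for $N$ copies of each cube. Hence the existing assignment can be extended along augmenting paths, and this keeps all earlier targets in use. The induction is complete, and (1) holds for the family $\mathcal Q$ of selected cubes.

Suppose that $g_{i(Q,l)}(3Q)$ meets $g_{i(Q',l')}(3Q')$, with $Q'$ not larger than $Q$. Then the targets satisfy $W'\subset\Lambda W$. By construction $Q'$ cannot belong to a later generation than $Q$. So each of our sets meets fewer than $\Lambda^d$ others, and (2) follows.
\end{proof}

\begin{prop}\label{prop:separation}
Let $h_1,\dots,h_N$ be thin elements of norm at most $\eta$, with $N\leq N_0K$ and $\eta$ small. Then $h_l=\prod_{i\leq k,\,c\leq C}h_{l,i,c}$, where each factor is a product of pieces of $h_l$, and
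\[
\Big\|\prod_{l,i}g_ih_{l,i,c}g_i^{-1}\Big\|\leq C\eta\qquad\text{for every }c.
\]
\end{prop}

\begin{proof}
For each set $O$ carrying a piece of some $h_l$, choose a dyadic cube meeting $O$ with side in $[\diam O,2\diam O)$. The union of these cubes has measure at most $2^dN\eps^{\kappa+2}$, so Lemma \ref{lem:packing} applies. Assign $O$ to the $Q\in\mathcal Q$ containing its cube. Then $O\subset3Q$.

Let $h_{l,i,c}$ be the product of the pieces of $h_l$ assigned to those $Q$ for which $(Q,l)$ has label $i$ and color $c$. For fixed $c$ the conjugated pieces are supported in disjoint sets $g_i(O)$. By \eqref{eq:cocycle} and \eqref{eq:chain}, conjugation by $g_i$ multiplies the norm of a piece by at most $C$. Remark \ref{rem:glue} finishes the proof.
\end{proof}

\part{Proofs of the main theorems}

\section{Halving the norm by small commutators}

\begin{defn}
An \emph{$\eps$-move} replaces $x=ahb$ by $x'=a(ghg^{-1})b$, where $a,h,b,g\in G_5$ have norms at most $\eps$.
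\end{defn}

For such a move
\begin{equation}\label{eq:move}
x=[aha^{-1},aga^{-1}]\,x',
\end{equation}
and $x$, $x'$ and both entries of the commutator have norms at most $C\eps$. Interchanging two adjacent small factors is a move, since $h_2h_1=h_1^{-1}(h_1h_2)h_1$.

\begin{prop}\label{prop:halving}
Let $\kappa'=19(\sigma+1)$, let $\eps$ be small, and let $1\leq\rho\leq\frac54$. Every $f\in G_\rho$ with $\eta=\|f\|\leq\eps^{\kappa'}$ can be changed by at most $K^{40}$ $\eps$-moves into some $f'\in G_{\rho+C\eps}$ with $\|f'\|\leq\eta/2$.
\end{prop}

\begin{proof}
\emph{Step 1: removing the smooth part.}
Write $f=\Phi(u)$. Let $u_0$ be a mollification of $u$ at scale $\nu=\eps^{\sigma+1}$, and put $h=f\,\Phi(u_0)^{-1}$. By Lemma \ref{lem:Phi},
\begin{equation}\label{eq:high}
\|h\|\leq C\eta,\qquad\|\vv_h\|_0\leq C\nu\eta,\qquad\|u_0\|_{s+4}\leq C\nu^{-4}\eta.
\end{equation}
Let $Y_0$ be $x\cdot\partial_x$ in case (D), and $q\cdot\partial_q+p\cdot\partial_p+2z\partial_z$ in case (C). Write $Y_0=\sum_{a=1}^dP_aY_a$. The $P_a$ are the coordinates in case (D), and $q_i$, $p_i$, $2z-p\cdot q$ in case (C). A direct computation gives
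\[
\sum_{a=1}^d[Y_a,X_{P_au_0}]-[Y_0,X_{u_0}]=d'X_{u_0},
\]
with $d'=d+1$ in case (D) and $d'=2n+4$ in case (C). Thus $X_{u_0}=\sum_{a=0}^d[Y_a,X_{v_a}]$, where the $v_a$ are fixed polynomial multiples of $u_0$.

Put $\tau=\nu^5$ and $b_a=\Phi(v_a/\tau)$. Let $\gamma_a\in G_5$ be the time-$\tau$ map of $Y_a$, cut off outside $I_3$. Then $d+1$ moves change $\Phi(u_0)=\Phi(u_0)\prod_ab_ab_a^{-1}$ into
\[
e_0=\Phi(u_0)\prod_a(\gamma_ab_a\gamma_a^{-1})b_a^{-1}.
\]
All these factors have $C^{\sigma+2}$ norm $O(\nu^{-9}\eta)$. By Lemma \ref{lem:Phi} (2), \eqref{eq:chain} and \eqref{eq:linear-conj},
\[
\vv_{e_0}=\CL\Big(u_0+\sum_a\frac{\gamma_{a*}v_a-v_a}{\tau}\Big)+O(\nu^{-18}\eta^2).
\]
The derivative of $\gamma_{a*}X_{v_a}$ with respect to time at $0$ is $-[Y_a,X_{v_a}]$. So the potential in parentheses has $C^s$ norm $O(\tau\nu^{-4}\eta)$. Hence $\|e_0\|\leq C\nu\eta$.

\smallskip\noindent\emph{Step 2: averaging.}
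Split $h=h_N\cdots h_1$ by Corollary \ref{cor:split}, with $N=K^3$. Then $\|h_i\|\leq C\eta/N$ and $\|\vv_{h_i}\|_0\leq C\nu\eta/N$. Choose independent vectors $t_i$ such that $t_i/(c\eps)$ has a fixed smooth density in the unit ball. Cut off the translations to get $\beta_i\in G_5$ with $\beta_i=\tau^{t_i}$ on $I_2$ and $\|\vv_{\beta_i^{\pm1}}\|_{\sigma+1}\leq\eps$. Put
\[
h_i'=\beta_i^{-1}h_i\beta_i,\qquad\psi_i=h'_{i-1}\cdots h'_1,\qquad h'=h'_N\cdots h'_1.
\]
Then $h'\in G_{\rho+C\eps}$ and $\|h'\|\leq C\eta$. By \eqref{eq:cocycle} and \eqref{eq:chain}, for almost every $x\in I_{3/2}$,
\[
D^\sigma\vv_{h'}(x)=\sum_{i=1}^NZ_i(x)+O(\eps\eta),\qquad Z_i(x)=(D^\sigma\vv_{h_i})\big(\tau^{t_i}\psi_i(x)\big).
\]
The map $\psi_i$ depends only on $t_1,\dots,t_{i-1}$. Given these, $\tau^{t_i}\psi_i(x)$ has a smooth density whose derivatives of order $\sigma$ have $L^1$ norm at most $C\eps^{-\sigma}$. Integration by parts bounds the conditional mean of $Z_i(x)$ by $C\eps^{-\sigma}\nu\eta/N=C\eps\eta/N$. Also $|Z_i(x)|\leq C\eta/N$. So Azuma's inequality for bounded martingale differences gives
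\[
\big(\E|D^\sigma\vv_{h'}(x)|^K\big)^{1/K}\leq C\eta\big(\sqrt{K/N}+\eps\big)\leq C\eta/K.
\]
Integrating in $x$, we can fix the $t_i$ so that $\|D^\sigma\vv_{h'}\|_{L^K}\leq C\eta/K$.

\smallskip\noindent\emph{Step 3: truncation.}
Split $h'$ into $K$ factors $y$ by Corollary \ref{cor:split}. Each satisfies $\|y\|\leq C\eta/K$ and $\|D^\sigma\vv_y\|_{L^K}\leq C\eta/K^2$. By Lemma \ref{lem:truncation}, $h'$ is then a product of $K$ elements of norm at most $C\eta/K^2$ and of $N_0K$ thin elements of norm at most $C\eta/K$.

\smallskip\noindent\emph{Step 4: separation.}
Factor the thin elements by Proposition \ref{prop:separation}. Conjugate each factor by its $g_i$, and reorder so that the factors of each color are adjacent. There are at most $CK^{17}$ factors, so this takes at most $CK^{34}$ moves. The result $f'$ is a product of $e_0$, of $K$ elements of norm at most $C\eta/K^2$, and of $C$ elements of norm at most $C\eta/K$. Hence $\|f'\|\leq C\eta/K\leq\eta/2$.

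Throughout, the norms of the factors add up to at most $C\nu^{-9}\eta$, which is much less than $\eps$. So all the replacements are $\eps$-moves. Each of the four steps enlarges the supporting cube by at most $C\eps$.
\end{proof}

\section{Proof of Theorem \ref{thm:local} for integer exponents}\label{sec:repetition}

Let $z$ be the last coordinate. Choose a smooth function $\zeta(z)$ which equals $11$ on $[-5,16]$, is positive on $[-5,20)$, and equals $(20-z)^2$ near $20$. Let $\varphi_t$ be the flow of $\zeta\partial_z$. For $|z|\leq5$ and large $t$,
\[
\varphi_t(z)=20-\frac1{t+z/11+\mathrm{const}}.
\]
In case (D) consider the field $\zeta(z)\partial_z$. In case (C) consider $X_\zeta$, whose flow is $(q,\varphi_t'(z)p,\varphi_t(z))$. The forward orbit of $I_5$ is bounded. Cut off the field away from this orbit, and let $\Sigma\in G_{\rho_*}$ be the time-one map.

The sets $\Sigma^\nu(I_5)$, $\nu\geq0$, are disjoint. By the formula above, the derivatives of $\vv_{\Sigma^\nu}$ on $I_5$ and those of $\Sigma^{-\nu}$ on $\Sigma^\nu(I_5)$ grow at most polynomially in $\nu$. So there is $A\geq0$ such that
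\begin{equation}\label{eq:poly}
\|\Sigma^\nu x\Sigma^{-\nu}\|\leq C(1+\nu)^A\|x\|\qquad\text{for all small }x\in G_5.
\end{equation}

Put $\eps_j=j^{-2A-3}$ for $j\geq j_0$, with $j_0$ large. Choose $\eta_0>0$ such that $2^{j_0-j}\eta_0\leq\eps_j^{\kappa'}$ for all $j\geq j_0$. Given $f\in G_1$ with $\|f\|\leq\eta_0$, apply Proposition \ref{prop:halving} successively with $\eps=\eps_{j_0},\eps_{j_0+1},\dots$. The supports of the outputs stay in $I_{5/4}$, because $\sum\eps_j$ is small.

List all the moves in order. By \eqref{eq:move} we obtain sequences in $G_5$ with
\[
x_0=f,\qquad x_\nu=[a_\nu,b_\nu]\,x_{\nu+1}\quad(\nu\geq0).
\]
The round with parameter $\eps_j$ has at most $j$ moves. If the $\nu$-th move belongs to it, then $1+\nu\leq j^2$, and $x_\nu,x_{\nu+1},a_\nu,b_\nu$ have norms at most $C\eps_j$. The sum $\sum_{j\geq j_0}j^{1+2A}\eps_j$ is small. So by \eqref{eq:poly} the disjointly supported products
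\[
\mathbf a=\prod_{\nu\geq0}\Sigma^\nu a_\nu\Sigma^{-\nu},\quad
\mathbf b=\prod_{\nu\geq0}\Sigma^\nu b_\nu\Sigma^{-\nu},\quad
\mathbf x=\prod_{\nu\geq0}\Sigma^\nu x_\nu\Sigma^{-\nu},\quad
\mathbf y=\prod_{\nu\geq0}\Sigma^\nu x_{\nu+1}\Sigma^{-\nu}
\]
converge in norm to small elements of $G_{\rho_*}$. They satisfy $\mathbf x=[\mathbf a,\mathbf b]\,\mathbf y$ and $\mathbf x=f\,\Sigma\mathbf y\Sigma^{-1}$. Therefore
\[
f=[\mathbf a,\mathbf b]\,[\mathbf y,\Sigma].
\]
The map $\Sigma$ lies in the identity component, and so do $\mathbf a,\mathbf b,\mathbf y$ by Proposition \ref{prop:Psi}.\qed

\section{Proof of Theorem \ref{thm:local} for non-integer exponents}

In this section we are in case (C), with $0<\delta<1$ and $s=r+1+\delta$. We write $[W]_s$ for the $\delta$-H\"older seminorm of $D^{r+1}W$, and $\Xi=(\xi,\upsilon,\zeta)$ for the frequencies dual to $(q,p,z)$. A \emph{symbol} is a real even smooth function on $\R^d\setminus0$ which is homogeneous of degree $0$.

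Let $\mathcal A$ be the group of derivatives at $0$ of smooth compactly supported contact isotopies fixing $0$. Such an isotopy can be taken with support in any given neighborhood of $0$. For $A\in\mathcal A$ we have $A^*dz=\mu(A)dz$ and $\det A=\mu(A)^{n+1}$. The potentials $z$, $p_1z$ and the quadratic forms in $(q,p)$ show that $\mathcal A$ contains $Sp(2n)$ and the maps
\begin{equation}\label{eq:linear-maps}
(q,p,z)\mapsto(\lambda q,\lambda p,\lambda^2z),\qquad(q,p,z)\mapsto(q+Sp+vze_1,\ bp,\ bz),
\end{equation}
where $\lambda,b>0$, $v\in\R$ and $S$ is symmetric.

\subsection{Contact scalings adapted to cones}

\begin{lem}\label{lem:cones}
For every $\theta>0$ there are finitely many symbols $m_a$ with $\sum m_a=1$, maps $A_a\in\mathcal A$ and numbers $c_a>0$ such that $\sum c_a\det A_a\leq\theta$ and
\[
\big[\mu(A_a)\,(m_a(D)W)\circ A_a^{-1}\big]_s\leq c_a[W]_s
\]
for all $W\in C^s$ whose Fourier transform vanishes near $0$.
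\end{lem}

\begin{proof}
Fix $\psi\in C_c^\infty(\R^d\setminus0)$ with $\sum_j\psi(2^{-j}\Xi)^2=1$. Let $N(m)$ be the $L^1$ norm of the inverse Fourier transform of $m\psi$. Suppose that $|A^{-T}\Xi|\leq\gamma|\Xi|$ on $\supp m$. The $j$-th dyadic piece of $m(D)W$ is bounded by $CN(m)2^{-js}[W]_s$. After composition with $A^{-1}$ its frequencies are at most $C\gamma2^j$. Since $s\notin\Z$, Bernstein's inequality gives the required estimate for $(m,A)$ with a constant $c$ such that
\begin{equation}\label{eq:cost}
c\det A=C\mu(A)^{n+2}\gamma^sN(m).
\end{equation}

\emph{Frequencies near the contact form.} Let $A_0$ be the first map in \eqref{eq:linear-maps}, and put $\lambda'=\min(1,\lambda^{-1})$. Let $m_0=\chi\big((\xi,\upsilon)/(\lambda'\zeta)\big)$, where $\chi$ is a fixed even bump function supported in the unit ball and equal to $1$ near $0$. Rescaling $(\xi,\upsilon)$ by $\lambda'$ shows that $N(m_0)\leq C$, and we may take $\gamma=2\lambda^{-2}$. So \eqref{eq:cost} is at most $C\lambda^{2(n+2-s)}$. Since $s\neq n+2$, we can fix $\lambda$ so that this is below $\theta/2$.

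\emph{The other frequencies.} Write $1-m_0$ as a sum of $2n$ symbols, on the support of each of which one coordinate of $(\xi,\upsilon)$ is comparable to $|\Xi|$. Let $m$ be one of them. After an orthogonal symplectic map, this coordinate is $\xi_1$. Constants $C'$ below depend on $m$ but not on $b$.

For $\omega\in\R^n$ let $S_\omega$ be the symmetric matrix with first row and column $\omega$ and all other entries zero. If $\xi_1\neq0$, the equations $\upsilon=S_\omega\xi$ and $\zeta=v\xi_1$ have a unique solution $(\omega,v)=\pi(\Xi)$. The map $\pi$ is even, homogeneous of degree $0$, and linear in $(\upsilon,\zeta)$. Take a smooth compactly supported partition of unity $\chi_1(\cdot-a)$, $a\in\Z^{n+1}$, and for $0<b<1$ put
\[
m_a=m\cdot\chi_1(\pi/b-a).
\]
At most $C'b^{-n-1}$ of these are nonzero. Let $A_a$ be the second map in \eqref{eq:linear-maps} with $S=S_\omega$ and $(\omega,v)=ba$. Then
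\[
\widetilde\Xi:=A_a^{-T}\Xi=\Big(\xi,\frac{\upsilon-S_\omega\xi}b,\frac{\zeta-v\xi_1}b\Big),\qquad\frac{\pi(\Xi)}b-a=\pi(\widetilde\Xi).
\]
Hence $m_a\psi=(m\psi)(A_a^T\widetilde\Xi)\,\chi_1(\pi(\widetilde\Xi))$. As a function of $\widetilde\Xi$, this has bounded support and bounded derivatives, uniformly in $a$ and $b$. So $N(m_a)\leq C'$ and $\gamma\leq C'$. The sum of \eqref{eq:cost} over $a$ is therefore at most $C'b^{n+2}b^{-n-1}=C'b$. It remains to take $b$ small.
\end{proof}

\begin{lem}\label{lem:transfer}
For every $\theta>0$ there are bounded operators $R_0:C^s_1\to C_2^{s+2}$ and $R_\nu:C^s_1\to C^s_2$, $1\leq\nu\leq N$, with $\sum_{\nu\geq0}R_\nu w=w$, and the following data for $\nu\geq1$:
\begin{enumerate}
\item time-one maps $g_\nu$ of smooth compactly supported contact isotopies, with $g_\nu(I_2)\subset I_1$;
\item compact sets $Z_\nu$ and numbers $c_\nu$ such that $\supp g_{\nu*}R_\nu w\subset Z_\nu$, $\|g_{\nu*}R_\nu w\|_s\leq c_\nu\|w\|_s$ and $\sum_\nu c_\nu1_{Z_\nu}\leq C\theta$.
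\end{enumerate}
The operators are also bounded when $s$ is replaced by any $s'\in(r+1,s)$.
\end{lem}

\begin{proof}
Take $m_a,A_a,c_a$ from Lemma \ref{lem:cones}. Let $\chi_Q$ be a partition of unity on $I_1$, subordinate to cubes $Q\subset I_2$ of a small common size and of bounded overlap. Let $\tau_Q$ be the translation taking the center of $Q$ to $0$.

Choose $g_a$, the time-one map of a smooth contact isotopy, with $g_a(0)=0$, $Dg_a(0)=A_a$, and $g_a\tau(I_2)\subset I_{1/2}$ for every translation $\tau$ taking a point of $I_2$ to $0$. To obtain it, follow a strong contact contraction by a map supported near $0$ which corrects the derivative. The $g_a$ are chosen before the size of the cubes.

Let $S_\Lambda$ be a smooth cutoff to the frequencies of size at most $\Lambda$, and put
\[
W_{Q,a}=m_a(D)(1-S_\Lambda)(w\circ\tau_Q^{-1}),\qquad R_{Q,a}w=\chi_Q\cdot(W_{Q,a}\circ\tau_Q),\qquad g_{Q,a}=g_a\tau_Q.
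\]
We cut off the isotopies defining $g_{Q,a}$ far away. The operator $R_0=1-\sum R_{Q,a}$ is smoothing. We have
\[
(g_{Q,a})_*R_{Q,a}w=\widetilde\chi\cdot\big(V\circ A_ag_a^{-1}\big),\qquad V=\mu(A_a)\,W_{Q,a}\circ A_a^{-1},
\]
where $\widetilde\chi$ is smooth and supported in $Z_{Q,a}=g_{Q,a}(\overline Q)$.

If the cubes are small, then $|\widetilde\chi|\leq2$ and $|Z_{Q,a}|\leq2|Q|\det A_a$, and $A_ag_a^{-1}$ is $2$-Lipschitz on a ball containing $Z_{Q,a}$. So the function above has $C^s$ norm at most $C[V]_s+C'\|V\|_{r+1}$, with $C'$ independent of $\Lambda$. Here $[V]_s\leq Cc_a\|w\|_s$ and $\|V\|_{r+1}\leq C'\Lambda^{-\delta}\|w\|_s$. For large $\Lambda$ the norm is thus at most $Cc_a\|w\|_s$. Moreover $\sum_{Q,a}c_a|Z_{Q,a}|\leq C\theta$.

Finally replace each pair $(R_{Q,a},g_{Q,a})$ by the $J$ pairs $(R_{Q,a}/J,\ \tau^tg_{Q,a})$. Here $t$ runs over the $J$ points of a fine grid in a small fixed ball, and $\tau^t$ is cut off outside $I_1$. If the grid is fine enough, each point lies in $\tau^tZ_{Q,a}$ for at most $CJ|Z_{Q,a}|$ values of $t$. This gives (2).
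\end{proof}

\subsection{The fixed point}

We conclude as Mather does in \cite{Ma1}. Fix a small $\theta$ and the data of Lemma \ref{lem:transfer}. The constants in $O(\cdot)$ may now depend on these data, while $C$ does not. For small $\eta$ let
\[
\mathcal C=\{w\in C^s_1:\|w\|_s\leq\eta\}.
\]
This is a compact convex subset of $C^{s'}$ for $r+1<s'<s$. For $w\in\mathcal C$ define elements of $G_2$ by
\[
F_0=\Phi(R_0w),\qquad F_\nu=\Psi_2(R_0w+\dots+R_\nu w)\quad(0<\nu<N),\qquad F_N=\Psi_1(w),
\]
and put
\[
\vartheta(w)=\prod_{\nu=1}^Ng_\nu F_\nu F_{\nu-1}^{-1}g_\nu^{-1}\in G_1.
\]
By Lemma \ref{lem:Phi} (2) and Proposition \ref{prop:Psi}, $\vv_{F_\nu}-\vv_{F_{\nu-1}}=\CL R_\nu w+O(\eta^2)$. So \eqref{eq:cocycle} and \eqref{eq:linear-conj} give
\[
\vv_{\vartheta(w)}=\sum_{\nu=1}^N(\CL g_{\nu*}R_\nu w)\circ\phi_\nu+O(\eta^2),\qquad\|\phi_\nu\|=O(\eta).
\]
The $Z_\nu$ are finitely many compact sets. Hence the bound $\sum c_\nu1_{Z_\nu}\leq C\theta$ persists for the sets $\phi_\nu^{-1}(Z_\nu)$ when $\eta$ is small. A H\"older quotient involves only two points, and therefore
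\[
\|\vartheta(w)\|\leq C\theta\eta+O(\eta^2).
\]

Choose $\theta$, then $\eta$, then $\eta_0$ small. For $f\in G_1$ with $\|f\|\leq\eta_0$, the map $w\mapsto\Psi_1^{-1}(f\vartheta(w))$ then sends $\mathcal C$ to itself. It is continuous in $C^{s'}$. Indeed the $R_\nu$ and $\Psi_\rho^{\pm1}$ are continuous for the smaller exponent, while $\Phi$, products and inverses are $C^0$-continuous, and on bounded sets $C^0$ convergence implies convergence for every smaller exponent.

By Schauder's theorem there is $w$ with $f\vartheta(w)=F_N$. Take $\rho_*$ large enough to contain all the supports. In the abelianization of the identity component of $G_{\rho_*}$ we have $[\vartheta(w)]=[F_N]-[F_0]$, and hence $[f]=[F_0]$. But $F_0$ is small in the class $(r+1,0)$, and a fixed smooth contact contraction conjugates it into $G_1$. So $[F_0]=0$ by Section \ref{sec:repetition}.\qed

\section{Wrap-up of the proofs of Theorems \ref{thm:contact} and \ref{thm:diff}}

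Let $G$ be one of the compactly supported groups on $M$ under consideration. Right translations are continuous. So $G_0$ is a subgroup. Moreover a subgroup is open and closed if, for every compact $Z\subset M$, it contains all elements supported in $Z$ which are close enough to the identity.

We recall the standard fragmentation \cite{Ly,Ba}. Cover $Z$ by finitely many open sets $V_1,\dots,V_N$. Elements $f$ near the identity correspond to small $C^s$ potentials $u$, with comparable norms. For diffeomorphisms this is done by an exponential map. For contactomorphisms, a neighborhood of the diagonal in $M\times M\times\R$ is identified with a neighborhood of the zero section of $J^1M$, and the Legendrian graph of $(f,\ell_f)$ becomes the graph of $j^1u$. Take a partition of unity $\chi_i$ on $Z$ subordinate to the cover, and let $f_i$ correspond to $(\chi_1+\dots+\chi_i)u$. If $f$ is supported in $Z$ and close to the identity, it is the product of the elements $f_{i-1}^{-1}f_i$. These are close to the identity and supported in $V_i$.

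Now let $H$ be a normal subgroup of $G_0$ containing some $h\neq\id$. Choose a nonempty open set $U$ with $h(U)\cap U=\emptyset$. We use the usual commutator trick \cite{Ep}: if $a,b\in G_0$ are supported in $U$, then
\[
[a,b]=[[a,h],b]\in H.
\]
The same conclusion holds for each $g(U)$, $g\in G_0$. These sets cover $M$, because $G_0$ is transitive on the connected manifold $M$.

By rescaling a chart, taken to be a Darboux chart in the contact case, each point of $M$ is the center of a copy of $I_{\rho_*}$ contained in some $g(U)$. Cover $Z$ by the interiors of finitely many of the corresponding copies of $I_1$. By fragmentation and Theorem \ref{thm:local}, every element supported in $Z$ and close enough to the identity belongs to $H$. Hence $H$ is open and closed, and $H=G_0$. Thus $G_0$ is simple. Being nonabelian, it is perfect.\qed

\end{document}
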